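\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\TT}{\mathcal{T}}

\begin{document}

\title[Monotonicity of the speed on trees without leaves]{On the monotonicity of the speed of biased random walks on Galton--Watson trees without leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\lambda$-biased random walk on a supercritical Galton--Watson tree without leaves, with mean offspring~$m$. Lyons, Pemantle and Peres conjectured that its speed is a decreasing function of $\lambda\in(0,m)$: when there are no dead ends, a stronger push away from the root should never slow the walk down. We prove this conjecture, with strict monotonicity, for every offspring law under which all vertices have at least two children. For an arbitrary offspring law without leaves, we prove strict monotonicity on $(0,1]$, which contains all biases pointing away from the root, and on $[3,m)$. The range $1<\lambda<3$ remains open when a vertex may have a single child.
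\end{abstract}

\maketitle

\section{Introduction and results}
\label{s_intro}

Let $\TT$ be a Galton--Watson tree. Write $\nu(x)$ for the number of children of a vertex~$x$, $\nu$ for the number of children of the root, and $\PP$, $\EE$ for the law of the tree and the corresponding expectation. We always suppose that
\begin{equation}
\label{hyp}
\nu\geq 1 \quad\text{a.s.},\qquad 1<m:=\EE[\nu]<\infty,
\end{equation}
and we set
\[
d:=\min\{k:\PP[\nu=k]>0\}.
\]
Given $\TT$ and $\lambda>0$, the \emph{$\lambda$-biased random walk} $(X_n,\,n\geq0)$ is the Markov chain that moves from a vertex~$x$ other than the root
\[
\text{to its parent with probability }\frac{\lambda}{\lambda+\nu(x)},
\]
and to each of its children with probability $1/(\lambda+\nu(x))$. From the root it moves to a uniformly chosen child. Thus, the smaller~$\lambda$ is, the more the walk is pushed away from the root. The generation of~$x$ is denoted by~$|x|$.

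Give the root an artificial parent, and let the walk use the general rule at the root as well. The \emph{escape probability} $\beta_\lambda=\beta_\lambda(\TT)$ is the probability, given~$\TT$, that this walk, started at the root, never visits the artificial parent. The following theorem collects all the results on the walk that we use without proof. Part~(i) is due to Lyons~\cite{Lyons}, part~(ii) to Lyons, Pemantle and Peres~\cite{LPP96}, and part~(iii) to A\"id\'ekon~\cite{Aid}\footnote{A\"id\'ekon's formula concerns the regime of positive speed, which is all of $(0,m)$ for trees without leaves.}.

\begin{theorem}
\label{t_known}
Suppose that~\eqref{hyp} holds and let $\lambda\in(0,m)$.
\begin{itemize}
\item[(i)] We have $\beta_\lambda>0$, $\PP$-a.s.
\item[(ii)] Almost surely, $|X_n|/n$ converges to a constant $v(\lambda)>0$.
\item[(iii)] If $\beta_0,\beta_1,\ldots$ are independent copies of $\beta_\lambda$, independent of~$\nu$, then
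\begin{equation}
\label{aidekon}
v(\lambda)=\EE\Bigl[\frac{(\nu-\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\Bigr]\Big/\,
\EE\Bigl[\frac{(\nu+\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\Bigr].
\end{equation}
\end{itemize}
\end{theorem}

The slowdown of transient walks in random media is usually explained by traps. On~$\mathbb Z$ the traps are the valleys of the potential, and Fribergh, Gantert and Popov~\cite{FGP} showed how they determine the probabilities of moving too slowly or too fast. On trees with leaves~\cite{LPP96} and on percolation clusters~\cite{FH} the traps are dead ends. There a stronger drift makes the traps more effective, and eventually the speed vanishes.

We are concerned with the converse question: can a stronger drift slow the walk down when there are no dead ends? Lyons, Pemantle and Peres~\cite{LPP96,LPP97} conjectured that it cannot, that is, that under~\eqref{hyp} the function~$v$ is decreasing on $(0,m)$. They also pointed out that the statement fails on more general trees, so that a proof has to use the Galton--Watson law. The survey~\cite{BF} discusses this problem and its place in the study of trapping.

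The known results concern small values of~$\lambda$. Ben Arous, Fribergh and Sidoravicius~\cite{BFS} proved monotonicity for $\lambda\leq 1/1160$, and A\"id\'ekon~\cite{AidNote} for $\lambda\leq 1/2$. For $d\geq2$, Song, Wang and Xiang~\cite{SWX} reached
\[
\lambda\leq \frac{d}{1+\sqrt{1-1/d}},
\]
which is about $1.17$ for $d=2$ and about $d/2$ for large~$d$. A computer-assisted argument going beyond the known range was recently given in~\cite{MK}. At the other end of the interval, the slope of~$v$ at $\lambda=m$ is given by the Einstein relation of~\cite{BHOZ}. To our knowledge, monotonicity on all of $(0,m)$ was not known for any non-constant~$\nu$ satisfying~\eqref{hyp}.

Our first result proves the conjecture for all trees in which every vertex is a branching point.

\begin{theorem}
\label{t_two}
{\bf At least two children.} Suppose that~\eqref{hyp} holds and that $d\geq2$. Then $v$ is continuous and strictly decreasing on $(0,m)$.
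\end{theorem}

When vertices with one child are allowed, the tree contains long pipes. We can still treat every bias directed away from the root, as well as all large values of~$\lambda$.

\begin{theorem}
\label{t_general}
{\bf General offspring law.} Suppose that~\eqref{hyp} holds. Then $v$ is continuous on $(0,m)$ and strictly decreasing on $(0,1]$. If $m>3$, it is also strictly decreasing on $[3,m)$.
\end{theorem}

No moment of~$\nu$ beyond the first is needed. We do not prove the conjecture in full: the case $d=1$, $1<\lambda<3$ is left open.

Like~\cite{AidNote,SWX}, we start from~\eqref{aidekon}. Those works use an \emph{upper} bound on the rate at which $\beta_\lambda$ decreases, and this bound deteriorates as~$\lambda$ approaches~$d$. We show that a \emph{lower} bound on this rate is enough, because the speed, written in a symmetric form, is locally an increasing functional of the escape probability. It then remains to prove inequalities at one fixed value of~$\lambda$. The main ones come from a one-dimensional structure. In a tree without leaves, the line of first children is a copy of $\mathbb Z_+$, and the subtrees hanging from it act as an i.i.d.\ environment that kills the walk. We use this independence through correlation inequalities.

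In Section~\ref{s_notations} we put~\eqref{aidekon} into symmetric form. Section~\ref{s_escape} describes how the escape probability depends on~$\lambda$, and Section~\ref{s_comparison} contains the comparison principle. Small and large values of~$\lambda$ are treated in Sections~\ref{s_small} and~\ref{s_large}, and the two theorems are deduced in Section~\ref{s_end}.

\section{Notation and basic facts}
\label{s_notations}

Let $\beta_{\lambda,1},\ldots,\beta_{\lambda,\nu}$ be the escape probabilities of the subtrees rooted at the children of the root, and set
\[
S_\lambda=\sum_{i=1}^\nu\beta_{\lambda,i},\qquad \gamma_\lambda=1-\beta_\lambda,\qquad t=\lambda-1.
\]
The index~$\lambda$ is dropped when no confusion is possible. The Markov property gives the usual recursion
\begin{equation}
\label{recursion}
\beta=\frac{S}{\lambda+S},\qquad \gamma=\frac{\lambda}{\lambda+S}.
\end{equation}
Let $\beta^{(n)}$ be the probability of reaching generation~$n$ before the artificial parent. Then $\beta^{(0)}=1$, the variable $\beta^{(n+1)}$ is obtained from the variables $\beta_i^{(n)}$ by~\eqref{recursion}, and $\beta^{(n)}$ decreases to~$\beta$. By induction on~$n$, we see that $\beta_\lambda$ is nonincreasing in~$\lambda$ and that $\beta\geq1-\lambda/d$. In particular,
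\begin{equation}
\label{lower}
\beta\geq 1-\frac{\lambda}{d},\qquad t+\beta\geq0,\qquad t+S\geq d-1.
\end{equation}

A prime always refers to an independent copy~$\TT'$ of the tree. We define
\[
D=\lambda-\gamma\gamma',\qquad g=\frac1{t+\beta+S'}.
\]
By~\eqref{recursion}, for every $y\in[0,1]$,
\begin{equation}
\label{Dy}
\lambda-(1-y)\gamma'=\gamma'(t+y+S').
\end{equation}
Hence $D=\gamma'/g>0$. Moreover, $D$ is bounded away from zero if $\lambda\neq1$, since $D\geq\lambda-1$ for $\lambda>1$ and $D\geq\lambda-\lambda^2$ for $\lambda<1$. Let
\begin{equation}
\label{PQ}
P=\EE[S'g]=\lambda\,\EE\Bigl[\frac{\beta}{D}\Bigr],\qquad
Q=\EE[\beta g]=\EE\Bigl[\frac{\beta\gamma'}{D}\Bigr].
\end{equation}
In the formula for~$P$ we used $S'\gamma'=\lambda\beta'$ and the symmetry of~$D$. By~\eqref{lower}, both $S'g$ and $\beta g$ take values in $(0,1]$.

For $\mu>0$ and a random variable $\xi$ with values in $(0,1]$, with independent copy~$\xi'$, we write
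\[
\Phi(\mu,\xi)=\EE\Bigl[\frac{\xi\xi'}{\mu-(1-\xi)(1-\xi')}\Bigr]\Big/\,
\EE\Bigl[\frac{\xi}{\mu-(1-\xi)(1-\xi')}\Bigr]
\]
whenever the denominators are positive and the expectations are finite. Finally, set
\[
F=F(\lambda)=\Phi(\lambda,\beta_\lambda).
\]

We often use Chebyshev's association inequality: two monotone functions of the same real random variable are positively correlated if they are monotone in the same direction, and negatively correlated otherwise.

\begin{lemma}
\label{l_speed}
For $\lambda\in(0,m)$ we have
\begin{equation}
\label{vF}
F=\frac{P-\lambda Q}{P},\qquad v=\frac{F}{2-F},\qquad 1-\lambda\leq F\leq\EE[\beta]<1.
\end{equation}
\end{lemma}

\begin{proof}
Given~$\nu'$, the variables $\beta,\beta_1',\ldots,\beta'_{\nu'}$ are exchangeable and $g$ is a symmetric function of them. So $\EE[\nu'\beta g]=\EE[S'g]=P$, and~\eqref{aidekon} reads $v=(P-\lambda Q)/(P+\lambda Q)$. By~\eqref{PQ}, $P-\lambda Q=\lambda\EE[\beta\beta'/D]$. This proves the two identities.

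The number $F$ is the mean of~$\beta'$ under the weight $\beta/D$, so $F\geq1-\lambda$ by~\eqref{lower}. For fixed~$\beta$ this weight is decreasing in~$\beta'$, and Chebyshev's inequality gives $F\leq\EE[\beta']$.
\end{proof}

It is therefore enough to study the monotonicity of~$F$.

\section{Estimates on the escape probability}
\label{s_escape}

The next lemma gives two lower bounds on the decrease of the escape probability.

\begin{lemma}
\label{l_flows}
Let $0<\lambda<\mu$. Then
\begin{equation}
\label{flow_large}
\beta_\mu\leq\frac{S_\lambda}{\mu+S_\lambda}.
\end{equation}
If moreover $\mu\leq d$, then
\begin{equation}
\label{flow_small}
\beta_\mu\leq1-\sqrt{\mu/\lambda}\;\gamma_\lambda.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from~\eqref{recursion} and $S_\mu\leq S_\lambda$. For the second, put $h^{(n)}=(1-\beta^{(n)})/\sqrt\lambda$. Then $h^{(0)}=0$ and
\[
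h^{(n+1)}=\Bigl(\sqrt\lambda+\frac{\nu}{\sqrt\lambda}-\sum_{i=1}^\nu h_i^{(n)}\Bigr)^{-1},
\]
where the expression in parentheses is positive. The function $\lambda\mapsto\sqrt\lambda+\nu/\sqrt\lambda$ decreases on $(0,\nu]$. By induction, each $h^{(n)}$ is nondecreasing on $(0,d]$, and so is the limit $\gamma_\lambda/\sqrt\lambda$.
\end{proof}

We also need continuity. It follows from the uniqueness theorem for~\eqref{recursion} in~\cite{LPP97}, but we include a short proof. The weight~$w$ used below comes from the invariant measure for the harmonic flow found by Lin~\cite{Lin} and Rousselin~\cite{Rou}.

\begin{lemma}
\label{l_cont}
For every $\lambda\in(0,m)$, we have $\beta_\mu\to\beta_\lambda$ a.s.\ as $\mu\to\lambda$. The function~$F$ is continuous on $(0,m)$.
\end{lemma}

\begin{proof}
In this proof only, let $\beta$ and $\tilde\beta$ denote the limits of $\beta_\mu$ as $\mu\uparrow\lambda$ and as $\mu\downarrow\lambda$, respectively, and define $S$, $\gamma$, $D$ from this~$\beta$. Both limits satisfy~\eqref{recursion} at~$\lambda$. Also $0<\tilde\beta\leq\beta_\lambda\leq\beta$ a.s., by Theorem~\ref{t_known}(i). Put $\rho=1-\tilde\beta/\beta$. Subtracting the two recursions, we get
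\begin{equation}
\label{rho}
\rho=(1-\tilde\beta)\bar\rho,\qquad\text{where }\ \bar\rho=\frac1S\sum_{i=1}^\nu\rho_i\beta_i.
\end{equation}
Consider the positive and bounded weight
\[
w=\frac{\lambda\beta\beta'}{D}=\frac{\beta'S}{t+\beta'+S}.
\]
Exchanging the $i$-th subtree of~$\TT$ with~$\TT'$ leaves $\beta'+S$ unchanged. Hence
\[
\EE[w\bar\rho]=\EE\Bigl[\sum_{i=1}^\nu\frac{\rho_i\beta_i\beta'}{t+\beta'+S}\Bigr]
=\EE\Bigl[\sum_{i=1}^\nu\frac{\rho'\beta'\beta_i}{t+\beta'+S}\Bigr]=\EE[w\rho']=\EE[w\rho],
\]
where the last step uses the symmetry of~$w$. Together with~\eqref{rho}, this gives $\EE[w\tilde\beta\bar\rho]=0$. So $\rho=0$ a.s., which is the first claim. By bounded convergence $P$ and~$Q$ are continuous, and so is~$F$.
\end{proof}

\section{Comparison of two values of the bias}
\label{s_comparison}

In this section $\lambda\in(0,m)\setminus\{1\}$ is fixed, and $F$ stands for the number $F(\lambda)$. We introduce the symmetric kernel
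\[
K_\mu(y,y')=\frac{2yy'-F(y+y')}{\mu-(1-y)(1-y')}.
\]
Its purpose is that
\begin{equation}
\label{sign}
\Phi(\mu,\xi)<F\quad\text{if and only if}\quad\EE[K_\mu(\xi,\xi')]<0,
\end{equation}
while $\EE[K_\lambda(\beta,\beta')]=0$. A direct computation gives
\begin{equation}
\label{dK}
\partial_yK_\lambda(y,y')=\frac{2y'(t+y')-F(t+y'^2)}{(\lambda-(1-y)(1-y'))^2}.
\end{equation}
Let $y_0=\max(0,1-\lambda/d)$. For $y\in[y_0,1]$, define
\[
I(y)=\EE\bigl[\partial_yK_\lambda(y,\beta')\bigr],\qquad
L(y)=\EE\Bigl[\frac{\gamma'(\beta'-F)}{(\lambda-(1-y)\gamma')^2}\Bigr].
\]
The function $I$ measures the response of the speed to an increase of the escape probability. The function~$L$ will be needed in Section~\ref{s_large}.

For $\lambda>1$, we bound both functions in terms of three moments. Given $y\in[y_0,1]$, put
\begin{equation}
\label{aks}
a=t+y,\qquad k=\frac\lambda a,\qquad s=\frac t\lambda,\qquad U=\frac{S'}{a+S'},
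\end{equation}
and
\[
M_0=\EE[(1-U)^2],\qquad M_1=\EE[U(1-U)],\qquad M_2=\EE[U^2].
\]
Observe that $1\leq k\leq1/s$, that $M_0+2M_1+M_2=1$, and that $M_2>0$. Also,
\begin{equation}
\label{betaU}
\beta'=\frac{U}{k(1-U)+U}.
\end{equation}

\begin{lemma}
\label{l_moments}
For $\lambda>1$ and $y\in[y_0,1]$,
\begin{align}
\lambda I(y)&\geq skM_0M_1+(2-sk^2)M_0M_2+2s(2k-1)M_1^2\label{Ibound}\\
&\qquad+\Bigl(4-\frac1k\Bigr)M_1M_2+M_2^2,\nonumber\\
\lambda L(y)&\geq(1-s)\bigl((2k-1)M_1^2-k^2M_0M_2\bigr).\label{Lbound}
\end{align}
\end{lemma}

\begin{proof}
From~\eqref{recursion} we have
\[
\frac{\beta'}{\gamma'}=\frac{S'}\lambda,\qquad
\frac{t+\beta'}{\gamma'}=t+S',\qquad
\frac{t+\beta'^2}{\gamma'^2}=\frac{t\lambda+2tS'+S'^2}{\lambda}.
\]
With~\eqref{Dy} and~\eqref{dK}, this yields
\begin{align*}
\lambda I(y)&=\EE\Bigl[\frac{2t(1-F)S'+(2-F)S'^2-Ft\lambda}{(a+S')^2}\Bigr]\\
&=2sk(1-F)M_1+(2-F)M_2-sk^2FM_0,\\
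\lambda L(y)&=\EE\Bigl[\frac{(1-F)S'-F\lambda}{(a+S')^2}\Bigr]
=(1-s)\bigl(k(1-F)M_1-k^2FM_0\bigr).
\end{align*}
Both expressions are nonincreasing in~$F$. Since $k+1/k\geq2$, we have
\[
\bigl(k(1-U)+U\bigr)\Bigl(\frac{1-U}k+U\Bigr)\geq1,
\]
and so $\beta'\leq U^2+U(1-U)/k$ by~\eqref{betaU}. Lemma~\ref{l_speed} then gives
\[
F\leq\bar F:=M_2+\frac{M_1}k.
\]
We replace $F$ by $\bar F$ in the two expressions, and use
\[
1-\bar F=M_0+\Bigl(2-\frac1k\Bigr)M_1,\qquad
2-\bar F=2M_0+\Bigl(4-\frac1k\Bigr)M_1+M_2.
\]
Expanding the products gives~\eqref{Ibound} and~\eqref{Lbound}.
\end{proof}

Let us call $\lambda\in(0,m)$ \emph{admissible} if $\lambda<1$, or $\lambda\geq2$, or $1<\lambda<2$ and $d\geq2$.

\begin{lemma}
\label{l_positive}
If $\lambda$ is admissible, then $I(y)>0$ for all $y\in[y_0,1]$.
\end{lemma}

\begin{proof}
Suppose first that $\lambda<1$. The numerator in~\eqref{dK} is the quadratic polynomial $(2-F)y'^2+2ty'-Ft$. By~\eqref{vF}, $F(2-F)>F\geq|t|$. The discriminant $4|t|(|t|-F(2-F))$ is therefore negative, and the polynomial is positive.

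In the other two cases $a\geq\lambda/2$. Indeed, $a\geq t\geq\lambda/2$ if $\lambda\geq2$, and $a\geq t+1-\lambda/2=\lambda/2$ if $d\geq2$. So $k\leq2$. As $sk\leq1$, we get $sk^2\leq2$, and~\eqref{Ibound} shows that $\lambda I(y)\geq M_2^2>0$.
\end{proof}

We say that $F$ \emph{decreases to the right of}~$\lambda$ if $F(\mu)<F(\lambda)$ for all $\mu>\lambda$ close enough to~$\lambda$. The following proposition lets us check this property with an explicit upper bound in place of~$\beta_\mu$.

\begin{proposition}
\label{p_comparison}
Let $\lambda$ be admissible. Suppose that, for all $\mu>\lambda$ close enough to~$\lambda$, there is a function $\xi_\mu$ of~$\TT$ such that
\[
\beta_\mu\leq\xi_\mu\leq\beta_\lambda\qquad\text{and}\qquad\Phi(\mu,\xi_\mu)<F(\lambda).
\]
Then $F$ decreases to the right of~$\lambda$.
\end{proposition}

\begin{proof}
For $\eta>0$, let $J=[\max(0,y_0-\eta),1]$. If $\lambda<\mu\leq\lambda+\eta$, then $\beta_\mu$ and $\xi_\mu$ take values in~$J$, by~\eqref{lower}. For small~$\eta$, the denominator of $K_\mu(y,y')$ is bounded away from zero on the compact set $\{(\mu,y,y')\in[\lambda,\lambda+\eta]\times J\times J\}$. So $\partial_yK_\mu$ is uniformly continuous there, and $I$ extends continuously to~$J$. By Lemma~\ref{l_positive}, we can choose~$\eta$ so that $\min_JI>0$.

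Changing one variable at a time and using the symmetry of~$K_\mu$, we obtain
\[
\EE[K_\mu(\xi_\mu,\xi'_\mu)]-\EE[K_\mu(\beta_\mu,\beta'_\mu)]
=\EE\Bigl[\int_{\beta_\mu}^{\xi_\mu}I_\mu(y)\,dy\Bigr],
\]
where
\[
I_\mu(y)=\EE\bigl[\partial_yK_\mu(y,\xi_\mu')+\partial_yK_\mu(y,\beta'_\mu)\bigr].
\]
By Lemma~\ref{l_cont}, both $\beta'_\mu$ and $\xi'_\mu$ converge a.s.\ to $\beta'_\lambda$ as $\mu\downarrow\lambda$. Hence $I_\mu\to2I$ uniformly on~$J$, and $I_\mu>0$ for $\mu$ close to~$\lambda$. For such~$\mu$,
\[
\EE[K_\mu(\beta_\mu,\beta'_\mu)]\leq\EE[K_\mu(\xi_\mu,\xi'_\mu)]<0,
\]
and we conclude by~\eqref{sign}.
\end{proof}

\section{Small values of \texorpdfstring{$\lambda$}{lambda}}
\label{s_small}

In this section we prove the following statement.

\begin{proposition}
\label{p_small}
Suppose that $\lambda<1$, or that $d\geq2$ and $1<\lambda<2$. Then $F$ decreases to the right of~$\lambda$.
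\end{proposition}

We use the bound~\eqref{flow_small}. It changes~$D$ only by a constant factor, so the problem reduces to one inequality between averages of~$g$.

\subsection{Reduction to an inequality at fixed bias}

Let $G=\EE[g]=\EE[\gamma/D]$, which is finite since $\lambda\neq1$. Put $r=\sqrt{\mu/\lambda}$ and $\xi_\mu=1-r\gamma$. For $\mu>\lambda$ close to~$\lambda$ we have $\mu\leq d$, so $\beta_\mu\leq\xi_\mu\leq\beta$ by Lemma~\ref{l_flows}. Also $\mu-(1-\xi_\mu)(1-\xi'_\mu)=r^2D$. Using~\eqref{PQ}, we find
\[
1-\Phi(\mu,\xi_\mu)=\frac{r\,\EE[(1-r\gamma)\gamma'/D]}{\EE[(1-r\gamma)/D]}
=\frac{r\bigl(Q-(r-1)(G-Q)\bigr)}{P/\lambda-(r-1)G}.
\]
The logarithmic derivative of this function of~$r$ at $r=1$ is
\[
1-\frac{G-Q}{Q}+\frac{\lambda G}{P}=2-\frac{FG}{Q}.
\]
In view of Proposition~\ref{p_comparison}, it remains to show that
\begin{equation}
\label{key_small}
FG<2Q.
\end{equation}

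\subsection{Trees with at least two children}

If $d\geq2$, then $t+S'\geq1$ by~\eqref{lower}. Since $0<\beta<1$, it follows that
\[
\frac1{\lambda+S'}<g<\frac1{t+S'}\leq\frac2{\lambda+S'}.
\]
Using the independence of $\beta$ and~$S'$, and then~\eqref{vF}, we obtain
\[
2Q>2\,\EE[\beta]\,\EE\Bigl[\frac1{\lambda+S'}\Bigr]>\EE[\beta]\,G\geq FG.
\]
This is~\eqref{key_small}.

\subsection{Bias directed away from the root}

Now let $\lambda<1$, with $d$ arbitrary. We single out the first child and write
\[
S'=\beta_1'+Y,\qquad W=t+\beta+\beta_1',\qquad g=\frac1{W+Y}.
\]
The variables $\beta$, $\beta_1'$ and $Y\geq0$ are independent, and $W\geq1-\lambda>0$. Set $b=\EE[Yg]$. Then $0<b<1$, because $\PP[\nu\geq2]>0$. Since $\EE[\beta_1'g]=Q$ and $(W+Y)g=1$, we have
\begin{equation}
\label{sumrule}
P=Q+b,\qquad tG+2Q+b=1.
\end{equation}
By~\eqref{vF} and~\eqref{sumrule},
\[
P(FG-2Q)=G(b-tQ)-2Q(Q+b)=Gb-Q(1+b).
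\]
So~\eqref{key_small} is equivalent to
\begin{equation}
\label{key_b}
Gb<Q(1+b).
\end{equation}
We distinguish two cases.

\smallskip\noindent\emph{Case 1: $\lambda b\leq1-\lambda$.}
On $\{\nu\geq2\}$ we have $S>1-\lambda$, and hence $t+\beta>0$. Therefore $P=1-\EE[(t+\beta)g]<1$. By~\eqref{sumrule}, $(1-\lambda)G=Q+P-1<Q$. Consequently
\[
Gb<\frac{Qb}{1-\lambda}\leq Q(1+b),
\]
the last inequality being the assumption of this case.

\smallskip\noindent\emph{Case 2: $\lambda b>1-\lambda$.}
Let $G_0=\EE[1/W]$. Both $1/W$ and $\EE[Y/(W+Y)\mid W]$ are nonincreasing functions of~$W$, so
\[
bG_0\leq\EE\Bigl[\frac{Y}{W(W+Y)}\Bigr]=G_0-G.
\]
In particular $G\leq(1-b)G_0$, and applying the last display once more gives
\begin{equation}
\label{harris}
Gb\leq(1-b)(G_0-G).
\end{equation}
To estimate $G_0-G$, note that $W$ has the same law as $W'=t+\beta+\beta'$, and that $D=W'-\beta\beta'$. Thus
\[
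G_0-G=\EE\Bigl[\frac1{W'}-\frac{\gamma'}D\Bigr]
=\EE\Bigl[\frac{\beta'}D\Bigr]-\EE\Bigl[\frac{\beta\beta'}{W'D}\Bigr].
\]
Since $W'\leq1+\lambda$ and $\lambda\EE[\beta\beta'/D]=P-\lambda Q$, we get
\[
G_0-G\leq\frac P\lambda-\frac{P-\lambda Q}{\lambda(1+\lambda)}=\frac{2Q+b}{1+\lambda}.
\]
By~\eqref{harris}, it now suffices to check that $(1-b)(2Q+b)<(1+\lambda)Q(1+b)$, that is,
\[
(1-b)b<Q\bigl(\lambda-1+(3+\lambda)b\bigr).
\]
In the present case the right-hand side is larger than $3Qb$. Moreover $2Q\geq1-b$, by~\eqref{sumrule} and $t<0$. This proves~\eqref{key_b}, and the proof of Proposition~\ref{p_small} is complete. \qed

\section{Large values of \texorpdfstring{$\lambda$}{lambda}}
\label{s_large}

This section is devoted to the following statement.

\begin{proposition}
\label{p_large}
Let $\lambda<m$. Suppose that $\lambda\geq3$, or that $\lambda\geq2$ and $d\geq2$. Then $F$ decreases to the right of~$\lambda$.
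\end{proposition}

Let us first explain the difficulty. We will use~\eqref{flow_large} and reduce the problem to the positivity of $I+L$. In the sum of~\eqref{Ibound} and~\eqref{Lbound}, the only term that can be negative is a multiple of $M_0M_2$. It would dominate if $S'$ were either very small or very large, with almost no mass in between, since $M_1$ would then be negligible. The branching structure rules this out. If both small and large values are present, then a vertex whose other children contribute little can also have one child with a large escape probability, and this produces an intermediate value of~$S'$.

\subsection{A lower bound on the intermediate values}

We keep the notation~\eqref{aks} and set $j=\min(d,2)$.

\begin{lemma}
\label{l_intermediate}
For $\lambda>1$ and $y\in[y_0,1]$,
\begin{equation}
\label{intermediate}
M_0(kM_1+M_2)\leq\frac{(a+1)^2}{ja}\,M_1\Bigl(M_0+\frac{2M_1}k+\frac{M_2}{k^2}\Bigr).
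\end{equation}
\end{lemma}

\begin{proof}
Define
\[
B=\EE\Bigl[\frac{\beta'}{(a+\beta')^2}\Bigr]\Big/\,\EE\Bigl[\frac1{(a+\beta')^2}\Bigr].
\]
Fix $i\leq j$. The $i$-th child of the root always exists, and $Y_i=S'-\beta_i'$ is independent of $\beta_i'$. For fixed~$Y_i$, the function $z\mapsto(a+z)^2/(a+Y_i+z)^2$ is nondecreasing. We apply Chebyshev's inequality to this function and to~$z$, under the law of $\beta_i'$ reweighted by $(a+z)^{-2}$. After averaging over~$Y_i$, we obtain
\[
\EE\Bigl[\frac{\beta_i'}{(a+S')^2}\Bigr]\geq B\,\EE\Bigl[\frac1{(a+S')^2}\Bigr].
\]
Since $S'\geq\sum_{i\leq j}\beta_i'$, summing over~$i$ gives
\begin{equation}
\label{M1B}
aM_1\geq jBM_0.
\end{equation}

Next, put $Z=k(1-U)+U$. By~\eqref{betaU}, $\beta'=U/Z$ and
\[
(a+\beta')Z=\lambda(1-U)+(a+1)U.
\]
The right-hand side lies between $\lambda$ and $a+1$, and $\lambda\leq a+1$. It follows that
\[
B\geq\frac{\lambda^2}{(a+1)^2}\,\frac{\EE[UZ]}{\EE[Z^2]}
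=\frac{a^2k^2}{(a+1)^2}\,\frac{kM_1+M_2}{k^2M_0+2kM_1+M_2}.
\]
Inserting this into~\eqref{M1B} proves the lemma.
\end{proof}

\subsection{Positivity of \texorpdfstring{$I+L$}{I+L}}

\begin{lemma}
\label{l_IL}
Under the assumptions of Proposition~\ref{p_large}, we have $I(y)+L(y)>0$ for all $y\in[y_0,1]$.
\end{lemma}

\begin{proof}
Adding~\eqref{Ibound} and~\eqref{Lbound}, we get
\begin{align}
\lambda(I+L)&\geq skM_0M_1+(1+s)(2k-1)M_1^2+\Bigl(4-\frac1k\Bigr)M_1M_2\label{ILbound}\\
&\qquad+M_2^2-(k^2-2)M_0M_2.\nonumber
\end{align}
If $k^2\leq2$, this is positive. Assume from now on that $k>\sqrt2$.

Since $\lambda\geq2$ and $\lambda=ak$, we have $a\geq t\geq1$ and $a\geq ak-1$. Thus $1\leq a\leq1/(k-1)$. The function $(a+1)^2/a$ increases on $[1,\infty)$, so
\[
\frac{(a+1)^2}a\leq\frac{k^2}{k-1}.
\]
Set
\[
\theta=\frac{k^2-2}{j(k-1)}.
\]
Multiplying~\eqref{intermediate} by $k^2-2$, we find
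\[
(k^2-2)M_0M_2\leq\theta k\bigl(k-j(k-1)\bigr)M_0M_1+2\theta kM_1^2+\theta M_1M_2.
\]
Comparing with~\eqref{ILbound}, we obtain $\lambda(I+L)\geq M_2^2>0$ as soon as
\begin{equation}
\label{three}
\theta\bigl(k-j(k-1)\bigr)\leq s,\qquad 2\theta k\leq(1+s)(2k-1),\qquad\theta\leq4-\frac1k.
\end{equation}

Suppose that $j=2$ and $\lambda\geq2$. Then $s\geq1/2$ and $k\leq2$. Hence $k^2-2\leq k(k-1)$, which means that $\theta\leq k/2\leq1$. This gives the third inequality in~\eqref{three}. The first two follow from
\[
\theta(2-k)\leq\frac{k(2-k)}2\leq\frac12,\qquad
2\theta k\leq k^2\leq\frac32(2k-1),
\]
where the last inequality holds for all $k\in[1,2]$.

Suppose now that $j=1$ and $\lambda\geq3$. Then $s\geq2/3$ and $k\leq3/2$, so
\[
\theta=k+1-\frac1{k-1}\leq\frac12.
\]
The left-hand sides in~\eqref{three} are then at most $1/2$, $k$ and $1/2$, respectively. All three inequalities hold again.
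\end{proof}

\subsection{Proof of Proposition~\ref{p_large}}

Take $\xi_\mu=S_\lambda/(\mu+S_\lambda)$, so that $\beta_\mu\leq\xi_\mu\leq\beta_\lambda$ by Lemma~\ref{l_flows}. At $\mu=\lambda$ we have $\xi_\mu=\beta$ and $\lambda\,\partial_\mu\xi_\mu=-\beta\gamma$. Since $\lambda>1$, all derivatives involved are bounded, and we may differentiate under the expectation. By symmetry,
\[
\lambda\frac{\mathrm d}{\mathrm d\mu}\EE[K_\mu(\xi_\mu,\xi'_\mu)]\Big|_{\mu=\lambda}
=-2\,\EE[\beta\gamma I(\beta)]-2\,\EE\Bigl[\frac{\lambda\beta(\beta'-F)}{D^2}\Bigr].
\]
Now $\lambda/D^2=1/D+\gamma\gamma'/D^2$, and $\EE[\beta(\beta'-F)/D]=0$ by the definition of~$F$. So the right-hand side equals
\[
-2\,\EE\bigl[\beta\gamma\bigl(I(\beta)+L(\beta)\bigr)\bigr],
\]
which is negative by Lemma~\ref{l_IL}. As $\EE[K_\lambda(\beta,\beta')]=0$, we deduce from~\eqref{sign} that $\Phi(\mu,\xi_\mu)<F(\lambda)$ for $\mu>\lambda$ close to~$\lambda$. Since $\lambda$ is admissible, Proposition~\ref{p_comparison} applies. \qed

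\section{Proofs of the theorems and the remaining case}
\label{s_end}

By Lemmas~\ref{l_speed} and~\ref{l_cont}, the function $F$ is continuous on $(0,m)$, and $v$ is a continuous, strictly increasing function of~$F$.

Suppose that $F$ decreases to the right of every point of an open interval, and let $\lambda_1<\lambda_2$ belong to this interval. The minimum of~$F$ on $[\lambda_1,\lambda_2]$ can only be attained at~$\lambda_2$, so $F(\lambda_2)<F(\lambda_1)$. By continuity, $F$ is then strictly decreasing on the closure of the interval in $(0,m)$.

For any offspring law satisfying~\eqref{hyp}, this applies to $(0,1)$ by Proposition~\ref{p_small}, and to $(3,m)$ by Proposition~\ref{p_large}. This proves Theorem~\ref{t_general}. If $d\geq2$, the same two propositions cover the intervals $(0,1)$, $(1,2)$ and $(2,m)$, which proves Theorem~\ref{t_two}. \qed

\medskip

We end with a heuristic remark on the case left open; nothing above depends on it. Suppose that $\nu$ equals~$1$ with probability $1-\varepsilon$ and is extremely large otherwise. Then $\beta\approx(\lambda-1)/(\lambda^n-1)$, where $n$ is geometric with parameter~$\varepsilon$. Substituting this into~\eqref{vF} suggests that
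\[
v(\lambda)\approx\frac{\pi^2}{12}\,\varepsilon\qquad\text{for }\varepsilon\ll\lambda-1\ll1.
\]
The speed would thus be constant to leading order over a wide range of values of $\lambda-1$. A proof for $d=1$ and $1<\lambda<3$ would then have to be asymptotically exact on these trees, which the estimates of Section~\ref{s_large} are not.

\begin{thebibliography}{99}

\bibitem{AidNote}
E.~A\"id\'ekon (2013)
Monotonicity for $\lambda\leq1/2$.
Unpublished note.

\bibitem{Aid}
E.~A\"id\'ekon (2014)
Speed of the biased random walk on a Galton--Watson tree.
\emph{Probab. Theory Related Fields} {\bf 159}, 597--617.

\bibitem{BF}
G.~Ben Arous, A.~Fribergh (2016)
Biased random walks on random graphs.
In: \emph{Probability and Statistical Physics in St.~Petersburg}, Proc. Sympos. Pure Math. {\bf 91}, 99--153.

\bibitem{BFS}
G.~Ben Arous, A.~Fribergh, V.~Sidoravicius (2014)
Lyons--Pemantle--Peres monotonicity problem for high biases.
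\emph{Comm. Pure Appl. Math.} {\bf 67}, 519--530.

\bibitem{BHOZ}
G.~Ben Arous, Y.~Hu, S.~Olla, O.~Zeitouni (2013)
Einstein relation for biased random walk on Galton--Watson trees.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 49}, 698--721.

\bibitem{FGP}
A.~Fribergh, N.~Gantert, S.~Popov (2010)
On slowdown and speedup of transient random walks in random environment.
\emph{Probab. Theory Related Fields} {\bf 147}, 43--88.

\bibitem{FH}
A.~Fribergh, A.~Hammond (2014)
Phase transition for the speed of the biased random walk on the supercritical percolation cluster.
\emph{Comm. Pure Appl. Math.} {\bf 67}, 173--245.

\bibitem{Lin}
S.~Lin (2019)
Harmonic measure for biased random walk in a supercritical Galton--Watson tree.
\emph{Bernoulli} {\bf 25}, 3652--3672.

\bibitem{Lyons}
R.~Lyons (1990)
Random walks and percolation on trees.
\emph{Ann. Probab.} {\bf 18}, 931--958.

\bibitem{LPP96}
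R.~Lyons, R.~Pemantle, Y.~Peres (1996)
Biased random walks on Galton--Watson trees.
\emph{Probab. Theory Related Fields} {\bf 106}, 249--264.

\bibitem{LPP97}
R.~Lyons, R.~Pemantle, Y.~Peres (1997)
Unsolved problems concerning random walks on trees.
In: \emph{Classical and Modern Branching Processes}, IMA Vol. Math. Appl. {\bf 84}, 223--237.

\bibitem{MK}
M.~Mandarapu, S.~Kunkunuru (2026)
A computer-assisted proof of speed monotonicity for the biased random walk on a Galton--Watson tree beyond the known range.
arXiv:2609.29894.

\bibitem{Rou}
P.~Rousselin (2018)
Invariant measures, Hausdorff dimension and dimension drop of some harmonic measures on Galton--Watson trees.
\emph{Electron. J. Probab.} {\bf 23}.

\bibitem{SWX}
H.~Song, L.~Wang, K.~Xiang (2025)
The speed of a biased walk on a Galton--Watson tree without leaves is monotonic for low values of bias.
\emph{J. Appl. Probab.} {\bf 62}.

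\end{thebibliography}

\end{document}
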